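\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbf P}
\newcommand{\OO}{\mathcal O}
\newcommand{\ep}{\varepsilon}

\begin{document}
\title{On the Alexander--Hirschowitz theorem for an arbitrary projective variety}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\parbox{12cm}{\small
Let $F$ be a $0$-regular line bundle on a complex projective variety $X$. We show that general double points impose conditions of maximal rank on $F(3)$, and that the four exceptions of Alexander and Hirschowitz on projective space are the only ones. This gives a sharp effective form of their asymptotic vanishing theorem in multiplicity two. When $\deg X\ge 2$, we also prove that the embedding by $F(4)$ is generically identifiable in every subgeneric rank.}
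\medskip

\section{Introduction}
A hypersurface on an $n$-dimensional variety must satisfy $n+1$ linear conditions in order to be singular at a given point. It is a classical problem to decide whether the conditions coming from several general points are independent. On projective space the answer settles Waring's problem for a general form. On any variety it determines the dimensions of all the secant varieties.

Let us fix the notation. Throughout, $X\subseteq \PP^r$ is a reduced and irreducible projective variety over $\mathbf C$, of dimension $n\ge1$ and degree $e$. It may be singular. Let $L$ be a line bundle on $X$, and $W\subseteq H^0(X,L)$ a subspace of dimension $N$. For general points $p_1,\dots,p_s\in X$, put
\[ W_s=W(-2p_1-\dots-2p_s),\qquad w_s=\dim W_s .\]
We write $w_s(L)$ when $W=H^0(X,L)$. Counting conditions gives
\begin{equation}\label{count}
w_s(L)\ \ge\ \max\{0,\ h^0(L)-s(n+1)\}.
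\end{equation}

\begin{Definition}
The bundle $L$ is \emph{nondefective} if (\ref{count}) is an equality for every $s$.
\end{Definition}

Suppose that $L$ is very ample, and let $\sigma_s\subseteq\PP H^0(L)^*$ be the closure of the union of the spans of $s$ points of $X$. Terracini's lemma says that $\sigma_s$ has codimension $w_s(L)$. Thus $L$ is nondefective exactly when every $\sigma_s$ has the expected dimension.

For projective space the problem was solved in \cite{AH2}; see \cite{BO} for an exposition and the history.

\begin{Theorem}[Alexander--Hirschowitz]\label{AH}
Let $X=\PP^n$ and $L=\OO(d)$ with $d\ge3$. Then (\ref{count}) is an equality, unless
\[(n,d,s)=(2,4,5),\ (3,4,9),\ (4,3,7)\ \text{ or }\ (4,4,14).\]
\end{Theorem}

For arbitrary $X$, the same authors proved an asymptotic statement \cite[Theorem 1.1]{AH3}. Given a line bundle $F$ and a bound on the multiplicities, there is an integer $d_0$ such that general multiple points have maximal rank for $F(d)$ whenever $d\ge d_0$. The integer $d_0$ depends on $X$ and $F$, and no value is given for it.

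Explicit results for double points have since been obtained for particular families. These include Segre--Veronese varieties \cite{ABGO,Ba} and smooth quadrics \cite{CF}. For varieties invariant in an irreducible representation, \cite{BC} treats all $s$ outside a short interval. For adjoint embeddings of an arbitrary smooth variety there are effective theorems on the normality and syzygies of the first few secant varieties \cite{CP,La}. We know of no earlier explicit bound, valid on every variety, which controls the dimensions of all the secant varieties.

In this paper we find the best such bound in terms of Castelnuovo--Mumford regularity. Recall that $F$ is \emph{$0$-regular} if $H^i(X,F(-i))=0$ for all $i>0$.

\begin{Theorem}\label{main}
Assume $e\ge2$, and let $F$ be a $0$-regular line bundle on $X$. Then $F(3)$ is nondefective.
\end{Theorem}

If $e=1$, then the bundles $F(3)$ are precisely those of Theorem \ref{AH}. So its list of exceptions remains complete when all projective varieties are admitted. Twists $F(t)$ with $t\ge0$ are again $0$-regular. Hence, if $e\ge2$ and $F$ is $m$-regular, one may take $d_0=m+3$ for double points.

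After one more twist, decompositions become unique.

\begin{Theorem}\label{nodes}
Assume $e\ge2$. Let $L=F(4)$ with $F$ a $0$-regular line bundle, and let $s(n+1)<h^0(L)$. Then a general member of $|L|$ singular at $s$ general points has an ordinary double point at each of them. A general point of $\sigma_s$ lies in the span of exactly one set of $s$ points of $X$.
\end{Theorem}

For $e=1$, see \cite{Me,COV}. A theorem of Massarenti and Mella \cite{MM} deduces uniqueness from nondefectivity when the Gauss map is generically finite. It requires $(s+1)(n+1)\le h^0(L)$, and so in general misses the last value of $s$.

If $X$ is smooth, $A=\OO_X(1)$ and $B$ is nef, then $K_X+(n+1)A+B$ is $0$-regular by Kodaira vanishing. This gives a statement of Fujita type.

\begin{Corollary}
Let $X$ be smooth of dimension $n$, with $A$ very ample and $B$ nef, and let $L=K_X+mA+B$. If $m\ge n+4$, then $L$ is nondefective, except in the four cases of Theorem \ref{AH}. If $m\ge n+5$ and $A^n\ge2$, then the conclusions of Theorem \ref{nodes} hold for $L$.
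\end{Corollary}

Two ideas in the proof are borrowed. One is the differential Horace method of \cite{AH1,AH3}. The other is the stationarity argument of {\AA}dlandsvik \cite{Ad} and Nenashev \cite{Ne}, as developed by Taveira Blomenhofer and Casarotti \cite{BC}. The two were combined for Segre--Veronese varieties in \cite{ABGO,Ba}. In \cite{BC} the decisive hypothesis is the irreducibility of a representation. We replace it by an inequality between dimensions of linear systems, and deduce that inequality from regularity.

In \S\ref{sec.bal} we show that $F(1)$ and $F(2)$ are nondefective up to an error of $\binom n2$, and reduce Theorem \ref{main} to two numerical conditions. These are verified in \S\ref{sec.num}. They fail only for quartics on a quadric fourfold, which need a separate argument in \S\ref{sec.exc}. Theorem \ref{nodes} is proved in \S\ref{sec.nodes}. The examples in \S\ref{sec.ex} show that neither theorem holds with a smaller twist.

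\section{Balanced systems and the dimension of $\sigma_s$}\label{sec.bal}
We write $\kappa=\binom n2$ from now on.

\subsection{Balanced systems}
For a subspace $U\subseteq H^0(L)$, let $\rho(U)$ be the number of conditions imposed on $U$ by one general double point. If $U\neq0$, then by generic smoothness $\rho(U)-1$ is the dimension of the image of the rational map defined by $U$. In particular $\rho(U)=\min\{2,\dim U\}$ when $n=1$, so every line bundle on a curve is nondefective.

\begin{Definition}
A system $W$ of dimension $N>0$ is \emph{balanced} if
\[ \dim U\le \frac{\rho(U)}{n+1}\,N\qquad\text{for every subspace } U\subseteq W.\]
\end{Definition}

Taking $U=W$ shows that $\rho(W)=n+1$. The increments
\[\delta_k=w_{k-1}-w_k=\rho(W_{k-1})\]
form a nonincreasing sequence with sum $N$. The first half of the next proof is the stationarity argument; compare \cite[\S3]{BC}.

\begin{Lemma}\label{drop}
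Let $W$ be balanced. If $0<\delta_k\le n$, then $\delta_{k+1}<\delta_k$.
\end{Lemma}
\begin{proof}
Suppose that $\delta_k=\delta_{k+1}=\delta$ with $0<\delta\le n$. For general $p$, let $T_p\subseteq W^*$ be the annihilator of $W(-2p)$, which has dimension $n+1$. Put $S_j=T_{p_1}+\dots+T_{p_j}$.

The spaces $T_p\cap S_{k-1}\subseteq T_p\cap S_k$ both have dimension $n+1-\delta$, so they coincide. The first does not depend on $p_k$, and the second is symmetric in $p_1,\dots,p_k$. Hence they depend on none of the $p_i$. Call this space $K_p$.

Let $U\subseteq W$ be the annihilator of the span of the $K_p$, for general $p$. It does not depend on the $p_i$. Since all the $K_p$ lie in $S_{k-1}$, we have $W_{k-1}\subseteq U$. Since $U$ annihilates $K_p\subseteq T_p$, we have $\rho(U)\le\delta$. Therefore every system between $W_{k-1}$ and $U$ has $\rho=\delta$. Imposing $2p_1,\dots,2p_{k-1}$ in succession on $U$ leads to $W_{k-1}$, and so
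\[ \dim U=w_{k-1}+(k-1)\delta>(k-1)\delta .\]
On the other hand $N-w_{k-1}\le(k-1)(n+1)$, whence
\[ N-\dim U\le (k-1)(n+1-\delta).\]
Together these give $(n+1)\dim U>\delta N$. This contradicts the hypothesis.
\end{proof}

\begin{Proposition}\label{approx}
If $W$ is balanced, then for every $k\ge0$,
\begin{align}
w_k&\le\max\{N-k(n+1),\ \kappa\},\label{A}\\
w_k&\le\max\{N-k(n+1)+\kappa,\ 0\}.\label{B}
\end{align}
\end{Proposition}
\begin{proof}
If $w_k>N-k(n+1)$, then $\delta_k\le n$. By the lemma, the nonzero $\delta_j$ with $j>k$ are distinct and at most $n-1$. Their sum is $w_k$, so $w_k\le\kappa$.

If $w_k>0$, then $\delta_{k+1}\ge1$. By the lemma, those $\delta_j$ with $j\le k$ which differ from $n+1$ are distinct and at least $2$. Hence $\sum_{j\le k}(n+1-\delta_j)\le\kappa$, which is (\ref{B}).
\end{proof}

\subsection{Regular line bundles}
Let $F$ be $0$-regular, and let
\[X=X_n\supset X_{n-1}\supset\dots\supset X_0\]
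be a general flag of linear sections. By Bertini's theorem $X_j$ is reduced and irreducible for $j\ge1$, and $X_0$ consists of $e$ points. Each $F|_{X_j}$ is $0$-regular and globally generated, and $H^1(X_j,F(t))=0$ for $t\ge-1$; see \cite[\S1.8]{Laz}. Write
\[ h_j(t)=h^0(X_j,F(t)),\qquad m_j=h_j(0).\]
For $t\ge0$ and $j\ge1$, restriction of sections from $X_j$ to $X_{j-1}$ is surjective, and
\begin{equation}\label{rec}
h_j(t)=h_j(t-1)+h_{j-1}(t).
\end{equation}
Thus $h_j(t)$ is nondecreasing in $j$. In particular $e=m_0\le m_1\le\dots\le m_n$. For $t\ge1$, iteration gives
\begin{equation}\label{hilb}
h_j(t)=\sum_{i=0}^j h_i(t-1)=\sum_{i=0}^j\binom{j-i+t-1}{t-1}m_i .
\end{equation}

\begin{Lemma}\label{balanced}
Let $t\ge1$.
\begin{enumerate}
\item[i.] If $U\subseteq H^0(F(t))$ and $\rho(U)=j+1$, then $\dim U\le h_j(t)$.
\item[ii.] The ratio $h_j(t)/(j+1)$ is nondecreasing in $j$.
\end{enumerate}
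Consequently $H^0(F(t))$ is balanced.
\end{Lemma}
\begin{proof}
The map defined by $U$ has a nondegenerate image $Y$ of dimension $j$. At a general point $p$ its differential has rank $j$. A general linear section $X_j$ through $p$ is transverse to the kernel of the differential, so $X_j$ dominates $Y$. Hence no nonzero element of $U$ vanishes on $X_j$, which proves (i).

By (\ref{hilb}), the ratio in (ii) is the mean of the first $j+1$ terms of a nondecreasing sequence.
\end{proof}

For varieties of small degree we need to know that the $m_j$ actually grow.

\begin{Lemma}\label{growth}
Assume $e\ge2$.
\begin{enumerate}
\item[i.] The sequence $m_0,\dots,m_n$ increases strictly until it becomes constant. Hence $m_j\ge\min\{e+j,m_n\}$.
\item[ii.] We have $n\le m_n+e-2$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Suppose that $m_j=m_{j-1}$ with $1\le j<n$. Then $h_j(-1)=0$ by (\ref{rec}), and hence $h_j(-k)=0$ for all $k\ge1$. The restriction sequence gives $h_{j+1}(-k)=h_{j+1}(-k-1)$ for all $k\ge1$. These numbers vanish for large $k$. So $h_{j+1}(-1)=0$, that is, $m_{j+1}=m_j$.

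Since $m_n\ge2$, the morphism defined by $|F|$ has an image of some dimension $k$ with $1\le k\le m_n-1$. Choose a nonempty fibre, and the inverse image of a hyperplane which misses the corresponding point. These are disjoint closed sets, of dimensions at least $n-k$ and $n-1$. They lie in the linear span of $X$, which has dimension at most $n+e-1$. Thus $(n-k)+(n-1)<n+e-1$, which gives (ii).
\end{proof}

\subsection{Specialisation to a hyperplane}\label{sub.horace}
Assume $n\ge2$ and $e\ge2$. Let $L=F(3)$, and let $H=X_{n-1}$ be cut out by the linear form $x$. Define integers $P,Q,u,\ep$ by
\[ P=h_{n-1}(3)=un+\ep\quad(0\le\ep\le n-1),\qquad Q=h_{n-1}(2).\]

\begin{Theorem}\label{horace}
Suppose that $L|_H$ is nondefective, and that
\[ {\rm (I)}\quad u-\ep\ge\kappa,\qquad\qquad {\rm (II)}\quad Q-u-n\ep\ge\kappa.\]
Then $L$ is nondefective.
\end{Theorem}
\begin{proof}
Put $\eta=h^0(L)-s(n+1)$. It is enough to prove $w_s(L)\le\max\{\eta,0\}$ when $-n\le\eta\le n+1$. Let $v=s-u-\ep$. From (\ref{rec}) we get
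\begin{align}
h_n(2)-(v+\ep)(n+1)&=\eta+u-\ep,\label{id1}\\
h_n(1)-v(n+1)&=\eta-(Q-u-n\ep).\label{id2}
\end{align}
Since $h_n(1)\ge 2(n+1)$, the second identity and (II) show that $v\ge1$.

Choose general points $a_1,\dots,a_u,b_1,\dots,b_\ep$ on $H$, and $p_1,\dots,p_v$ on $X$. Define
\begin{align*}
R_0&=\{f\in H^0(L(-1)):\ f\text{ is singular at each }p_i,\ f|_H\text{ is singular at each }b_i\},\\
R&=\{f\in R_0:\ f(a_1)=\dots=f(a_u)=0\}.
\end{align*}

\smallskip\noindent Part I (the limit). We show that $w_s(L)\le\dim R$. This is a case of the differential Horace lemma. We give the proof, because the family is needed again in \S\ref{sec.nodes}.

Let $G$ be a complement of $xH^0(L(-1))$ in $H^0(L)$, so that $G\simeq H^0(L|_H)$. For $\tau\ne0$, every section of $L$ is uniquely of the form $\tau g+xf$, with $g\in G$ and $f\in H^0(L(-1))$.

Near each $a_i$ and $b_i$, trivialise $F$ and $\OO(1)$, and choose analytic coordinates $(y,x)$ with $y=(y_1,\dots,y_{n-1})$. Move $b_i$ to the point $b_i(\tau)$ with the same $y$ and with $x=\tau$. After dividing some of the equations by $\tau$, the conditions for $\tau g+xf$ to be singular at the $s$ points become
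\[\begin{array}{ll}
g=\partial_yg=f+\tau\partial_xg=0&\text{at }a_i,\\
g+f=\partial_yg+\partial_yf=f+\tau\partial_x(g+f)=0\quad&\text{at }b_i(\tau),\\
\tau g+xf\ \text{ is singular}&\text{at }p_i.
\end{array}\]
These linear equations are holomorphic in $\tau$. At $\tau=0$ they force $g|_H$ to be singular at the $a_i$ and to vanish at the $b_i$. Since $L|_H$ is nondefective and $h^0(L|_H)=un+\ep$, this gives $g=0$. The remaining equations say that $f\in R$. The claim follows by semicontinuity.

\smallskip\noindent Part II (the dimension of $R$). The points $b_i,p_i$ form a general $(\ep+v)$-tuple on $X$. Indeed $\ep<n$, and the pairs consisting of $\ep$ linearly independent points of $X$ and a hyperplane through them form an irreducible variety. This variety dominates both $X^\ep$ and the dual projective space.

The sections singular on $X$ at all the $b_i$ and $p_i$ have codimension at most $\ep$ in $R_0$. The system $H^0(F(2))$ is balanced. So (\ref{A}), (\ref{id1}) and (I) give
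\[\dim R_0\le \max\{\eta+u-\ep,\ \kappa\}+\ep\le \max\{\eta,0\}+u .\]
The kernel of the restriction of $R_0$ to $H$ has dimension $w_v(F(1))$. The system $H^0(F(1))$ is balanced as well. So (\ref{B}) and (\ref{id2}) give
\begin{equation}\label{kernel}
w_v(F(1))\le\max\{\eta+\kappa-(Q-u-n\ep),\ 0\},
\end{equation}
which is at most $\max\{\eta,0\}$ by (II).

Each general point $a_i$ imposes one new condition, until only this kernel is left. Hence
\[\dim R=\max\{\dim R_0-u,\ w_v(F(1))\}\le\max\{\eta,0\}.\qedhere\]
\end{proof}

\section{The numerical conditions}\label{sec.num}
We keep the notation of \S\ref{sub.horace}, and put $T=nQ-P$. By (\ref{hilb}),
\begin{equation}\label{PT}
P=\sum_{j=0}^{n-1}\binom{n-j+1}{2}m_j,\qquad
T=\sum_{j=0}^{n-1}\left[\kappa-\binom j2\right]m_j .
\end{equation}
All the coefficients are positive. Their sums are $\binom{n+2}3$ and $(n^3-n)/3$ respectively. Substituting $u=(P-\ep)/n$, our two conditions become
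\[ {\rm (I)}\quad P\ge n\kappa+(n+1)\ep,\qquad\qquad{\rm (II)}\quad T\ge n\kappa+(n^2-1)\ep .\]
Since $\ep\le n-1$, they follow respectively from
\[ P\ge P_0:=\frac{n^3+n^2-2}{2},\qquad T\ge T_0:=\frac{(n-1)(9n^2-6)}{6}.\]

\begin{Proposition}\label{numerics}
Let $n\ge2$ and $e\ge2$. Then {\rm (I)} and {\rm (II)} hold, unless $X$ is a quadric of dimension four and $F=\OO_X(1)$.
\end{Proposition}
\begin{proof}
Case $e\ge3$. Here $P\ge3\binom{n+2}3\ge P_0$. For (II) we use Lemma \ref{growth}.

If $m_n\ge5$, then $(m_j)$ is termwise at least $(3,4,5,5,\dots)$. Hence
\[T\ge\tfrac53(n^3-n)-3\kappa=\tfrac16(n-1)(10n^2+n)\ge T_0.\]
If $m_n=4$, then $n\le6$ and $(m_j)$ is at least $(3,4,4,\dots)$. Hence
\[T\ge\tfrac43(n^3-n)-\kappa=\tfrac16(n-1)(8n^2+5n),\]
which is at least $T_0$ because $n\le6$. If $m_n=3$, then every $m_j$ equals $3$, and $P=n\binom{n+2}2$. Thus $\ep=0$, and $T=n^3-n\ge n\kappa$.

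\smallskip
Case $e=2$, $n=2$. Here $P=6+m_1$ and $T=2+m_1$, and both must be at least $2+3\ep$. This is clear if $\ep=0$. If $\ep=1$, then $m_1$ is odd, so $m_1\ge3$.

\smallskip
Case $e=2$, $n\ge3$. Now $X$ is a quadric hypersurface in its span. The Picard group of any hypersurface of dimension at least three is generated by $\OO(1)$; see \cite[XII, Cor.~3.7]{SGA}. So $F=\OO_X(k)$, and $k\ge1$ because $m_n\ge2$. Therefore
\begin{equation}\label{quad}
m_j\ge j+2,
\end{equation}
with equality for all $j$ when $k=1$.

It follows that $P\ge\binom{n+3}4+\binom{n+2}3$. This is at least $3\binom{n+2}3$ for $n\ge5$. For $n=3,4$ it equals $25,55$, whereas $P_0=17,39$. So (I) holds.

When $k=1$, formula (\ref{PT}) gives $T=(n^3-n)(3n+14)/24$, and
\[T-T_0=\tfrac1{24}(n-1)(3n^3-19n^2+14n+24).\]
This is positive for $n\ge6$. It equals $-2,-4,-1$ for $n=3,4,5$. If $k\ge2$, then $m_1\ge5$, which raises $T$ by at least $2\kappa\ge6$, and so $T\ge T_0$.

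There remains $k=1$ with $n=3,4,5$. For $n=3$ we have $(P,\ep,T)=(25,1,23)$, and (II) asks for $T\ge17$. For $n=5$ we have $P=105$ and $\ep=0$, and (II) holds since $T=145\ge50$. The case $n=4$ is the stated exception.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We use induction on $n$. Curves are nondefective. For $n\ge2$, the section $H$ has degree $e$ and $F|_H$ is $0$-regular, so $F(3)|_H$ is nondefective. Apply Theorem \ref{horace} and Proposition \ref{numerics}. The one remaining case is Proposition \ref{quadric} below, whose proof uses the theorem only for $n=3$.
\end{proof}

\section{The exceptional case}\label{sec.exc}
On a quadric fourfold, the specialisation of \S\ref{sub.horace} really does leave a section behind. There $v=5$, and the square of the hyperplane through the five points $p_i$ survives in $F(1)$. To remove it we keep three orders of vanishing along $H$ in the limit.

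\begin{Proposition}\label{quadric}
Let $X\subset\PP^5$ be a reduced and irreducible quadric. Then $\OO_X(4)$ is nondefective. $(N=105=21\cdot5.)$
\end{Proposition}
\begin{proof}
We must find $21$ points at which no nonzero quartic on $X$ is singular. Quadrics and cubics on $X$ form spaces of dimensions $20$ and $50$. On a general hyperplane section, quadrics, cubics and quartics form spaces of dimensions $14$, $30$ and $55$. All these systems are balanced, by Lemma \ref{balanced} with $F=\OO(1)$.

Choose general points $p_1,\dots,p_5\in X$ and $a_1,\dots,a_{13}\in H=\{x=0\}$. Let $\ell$ be the linear form vanishing at the $p_i$. Put $D=\{\ell=0\}\subset X$ and $Z=D\cap H$. Then $Z$ is an irreducible surface.

\smallskip\noindent Part I (eighteen points). Let $V$ be the space of quartics singular at the $p_i$ and $a_i$, so that $\dim V\ge15$. We filter $V$ by the order of vanishing along $H$.

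The restrictions of $V$ to $H$ lie in the space $G$ of quartics on $H$ singular at the $a_i$. By Theorem \ref{main} in dimension three, $\dim G=3$.

By (\ref{A}), the cubics on $X$ singular at the $p_i$ form a space of dimension $25$. By (\ref{B}), the only quadric singular at the $p_i$ is $\ell^2$, up to a scalar. Hence these cubics restrict to a $24$-dimensional space $E$ on $H$. The elements of $E$ vanishing at the $a_i$ form a space $R$ of dimension $11$.

The graded pieces of $V$ therefore embed in $G$, $R$ and $\langle\ell^2\rangle$. Since $3+11+1=15$, they are equal to these spaces. So $V$ has a basis with leading terms $x^m\varphi$, where $\varphi$ runs through bases of $G$, $R$ and $\langle\ell^2\rangle$ for $m=0,1,2$ respectively. We call $m$ the weight.

\smallskip\noindent Part II (a net in $R$). Take general points $q_1,q_2\in H$ and $q\in Z$. Let $J$ be the direct sum of the spaces of $1$-jets on $H$ at $q_1$ and $q_2$, and of $1$-jets on $Z$ at $q$. It has dimension $4+4+3=11$. We claim that $R\to J$ is bijective.

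Consider the scheme formed by the five double points $2p_i$ of $X$, the double points $2q_1,2q_2$ of $H$, and the double point $2q$ of $Z$. Its trace on $D$ is contained in six general double points of $D$. By (\ref{A}) on $D$, these impose independent conditions on cubics.

Its residual with respect to $D$ consists of the double points $2q_1,2q_2$ of $H$ and the simple points $p_i$. By (\ref{A}) on $H$, the first two impose eight conditions on quadrics. The five general points $p_i$ then impose five more.

By the residual exact sequence, the whole scheme imposes independent conditions on cubics. Thus $E\to J$ is surjective. Its kernel has dimension $13$, and no nonzero element of it vanishes at all the general points $a_i$. This proves the claim.

Choose a basis of $R$ as follows. Let $f_1,f_2,f_3$ span the elements singular at $q_1$ and $q_2$. For $i=1,2$, take four elements whose $1$-jets are independent at $q_i$ and zero at the other of these two points. By the claim, $f_2/f_1$ and $f_3/f_1$ restrict to algebraically independent functions on $Z$. Also choose a basis $g_1,g_2,g_3$ of $G$ such that, for $j=1,2$, we have $g_i(q_j)\neq0$ exactly when $i=j$.

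\smallskip\noindent Part III (the last three points). Let $q_3\in H$ be general. In local coordinates $(y,x)$, take the points $(q_i,\tau\xi_i)$ for $i=1,2,3$. Apply the five operators $1,\ \partial_y,\ x\partial_x$ at each of them to the basis of $V$. This gives a $15\times15$ matrix, and it is enough to show that its determinant is nonzero.

Divide each column of weight $m$ by $\tau^m$, and let $\tau\to0$. The five entries of that column at the $i$-th point tend to
\[ \xi_i^m\,\big(\varphi(q_i),\ \partial_y\varphi(q_i),\ m\varphi(q_i)\big).\]
Expand the limiting determinant along the three groups of five rows. In a minor belonging to the $i$-th point, the exponent of $\xi_i$ is the total weight of the five columns. We compute the coefficient of $\xi_1^4\xi_2^4\xi_3^5$.

Suppose that the column of weight $2$ goes to the first or second point. Those two points then use all three columns of weight $0$. The third minor has five columns of weight $1$, and it vanishes because two of its rows are equal.

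So the column of weight $2$ goes to the third point, and each point receives one column of weight $0$. For $i=1,2$, subtract the last row of the minor from the first. The minor is then, up to sign, $g(q_i)$ times the determinant of the $1$-jets at $q_i$ of four elements of $R$. By our choice of bases only one term survives. Hence the coefficient is a nonzero multiple of the determinant of the $1$-jets, at $(q_3,1)$, of
\[ g_3,\quad \xi f_1,\quad \xi f_2,\quad \xi f_3,\quad \xi^2\ell^2,\]
regarded as functions of $(y,\xi)$.

This determinant is nonzero for general $q_3$ provided that the ratios of the five functions generate a field of transcendence degree four. That field contains
\[ \frac{f_2}{f_1},\qquad \frac{f_3}{f_1},\qquad \frac{g_3\ell^2}{f_1^2},\qquad \frac{\xi f_1}{g_3}.\]
The first three are functions on $H$. The third is nonzero and vanishes on $Z$, while the first two are algebraically independent on $Z$. Hence there is no irreducible polynomial relation among the three. The fourth involves $\xi$, so it is transcendental over them. This completes the proof.
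\end{proof}

\section{Nodes and uniqueness}\label{sec.nodes}
We need a variant of Proposition \ref{approx} in which one of the points is triple.

\begin{Lemma}\label{triple}
Let $n\ge2$ and $e\ge2$, and let $F$ be $0$-regular. If $k\ge1$ and $h^0(F(3))-k(n+1)\ge n^2$, then some section of $F(3)$ is singular at $k$ general points and has an ordinary double point at the first of them.
\end{Lemma}
\begin{proof}
Let $p$ be the first point, and let $W$ be the space of sections of $F(3)$ vanishing to order three at $p$. Since $F$ is globally generated, $F(3)$ separates $2$-jets at $p$. So $\dim W=h_n(3)-\binom{n+2}2$.

We claim that $W$ is balanced. By Lemma \ref{balanced} it suffices to show that $h_{n-1}(3)/n\le\dim W/(n+1)$. By (\ref{rec}), this is equivalent to
\[ n\,h_n(2)-h_{n-1}(3)\ge n\binom{n+2}2 .\]
By (\ref{hilb}), the left side is a combination of the $m_j$ with positive coefficients, whose sum is $\frac{2n}3\binom{n+2}2$. The claim follows, since $m_j\ge2$.

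Now
\[\dim W-(k-1)(n+1)\ge n^2-\binom{n+1}2=\kappa.\]
By (\ref{A}), the other $k-1$ double points impose independent conditions on $W$. Hence the sections of $F(3)$ singular at those points realise every $2$-jet at $p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nodes}]
For the first assertion we may take $s$ as large as possible, so that $\eta=h^0(L)-s(n+1)$ lies between $1$ and $n+1$. By symmetry it is enough to find an ordinary double point at one of the $s$ points.

If $n=1$, then $w_{s-1}\ge3$. At a general point the sections in $W_{s-1}$ vanish to orders $0,1,2,\dots$, and the assertion follows. So assume $n\ge2$. We apply the construction of \S\ref{sub.horace} to the $0$-regular bundle $F(1)$. The numbers $P,Q,T,u,\ep,v$ now refer to $F(1)$, while $m_j$ and $h_j$ still refer to $F$.

\smallskip\noindent Part I (two inequalities). In (\ref{PT}) we must replace $m_j$ by $h_j(1)\ge2(j+1)$. This gives $T\ge(n^3-n)(n+2)/4$, and
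\[T-T_0\ge\tfrac14(n-1)\big(n(n-1)(n-2)+4\big)>0.\]
Thus (II) holds strictly.

We also claim that $u-\ep\ge n^2-1$, which implies (I). It suffices to show that $P\ge(n+1)(n^2-1)$. By (\ref{hilb}), $P=h_{n-1}(4)\ge e\binom{n+3}4$. For $e=n=2$ this gives $P\ge10$, as required. For $e=2$ and $n\ge3$, inequality (\ref{quad}) gives $P\ge\binom{n+4}5+\binom{n+3}4$. So apart from $e=n=2$, we always have $P\ge\frac{12}5\binom{n+3}4$. Finally
\[ \tfrac{12}5\tbinom{n+3}4-(n+1)(n^2-1)=\tfrac1{10}(n+1)\big(n(n-2)(n-3)+10\big)>0 .\]

\smallskip\noindent Part II (the node). By (\ref{id1}),
\[h^0(F(3))-(v+\ep)(n+1)=\eta+u-\ep\ge n^2.\]
Lemma \ref{triple} shows that $R_0$ contains a section with an ordinary double point at $p_1$. Such sections form an open subset of $R_0$.

We have $\dim R_0=\eta+u$: the upper bound was proved in Theorem \ref{horace}, and the lower bound is a count of conditions. Since (II) is strict, (\ref{kernel}) shows that the kernel of restriction to $H$ has dimension at most $\eta-1$.

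Impose the points $a_1,\dots,a_u$ one at a time. Before each step, the restriction of the current system to $H$ has dimension at least two. So the hyperplanes of sections vanishing at a general point $a\in H$ vary with $a$, and their union is dense in the current system. A general one therefore meets our open subset. We conclude that $\dim R=\eta$, and that some $f\in R$ has an ordinary double point at $p_1$.

The linear equations in Part I of the proof of Theorem \ref{horace} have at least $\eta$ independent solutions for every $\tau$, and exactly $\eta$ at $\tau=0$. Their solutions thus form a vector bundle near $\tau=0$, and $(0,f)$ extends to a family of solutions $(g_\tau,f_\tau)$. For small $\tau\ne0$, the section $\tau g_\tau+xf_\tau$ has an ordinary double point at $p_1$. The $s$ double points impose independent conditions for this $\tau$, so the same conclusion holds for general points.

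\smallskip\noindent Part III (uniqueness). We use the following theorem of Chiantini and Ciliberto (\cite[Theorem 1.4]{CC1} and \cite[Corollary 2.7]{CC2}). Let $X\subset\PP^{N-1}$ be irreducible and nondegenerate, with $s(n+1)<N$. Suppose that a general hyperplane section singular at $s$ general points has isolated singularities at those points. Then a general point of $\sigma_s$ lies on exactly one $s$-secant $\PP^{s-1}$.

The hypothesis has just been verified. Since $s\le N-1-n$, the trisecant lemma shows that a general $s$-secant $\PP^{s-1}$ meets $X$ in only $s$ points. The theorem is proved.
\end{proof}

\section{Examples}\label{sec.ex}
\begin{Example}
The twist in Theorem \ref{main} cannot be lowered. Let $X=\PP^1\times\PP^1\subset\PP^3$ and $k\ge2$. The bundle $F=\OO(2k-2,0)$ is $0$-regular, and $F(2)=\OO(2k,2)$ has $3(2k+1)$ sections. Through $2k+1$ general points there passes a curve of type $(k,1)$, and its double is singular at all of them. So $F(2)$ is defective.
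\end{Example}

\begin{Example}
Nor can the twist in Theorem \ref{nodes} be lowered. On the same surface take $F=\OO(1,1)$, so that $h^0(F(3))=25$. By Theorem \ref{main} there is exactly one curve in $|F(3)|$ singular at eight general points. It is the double of the $(2,2)$-curve through them, and has no ordinary double points.
\end{Example}

\begin{Example}
No power of $\OO_X(1)$ works for all $X$, so some hypothesis such as regularity is needed. Fix $t$. Let $X\subset\PP^{m+1}$ be the cone over a smooth complete intersection curve in $\PP^m$, cut out by forms of degrees greater than $t$. Then $N=h^0(\OO_X(t))=\binom{m+1+t}t$.

The forms pulled back from $\PP^m$ give a subspace $U$ with $\rho(U)=2$ and $\dim U=N(m+1)/(m+1+t)$. For large $m$ we have $\dim U>2\lceil N/3\rceil$. Then $w_s>0$ for $s=\lceil N/3\rceil$, and $\OO_X(t)$ is defective.
\end{Example}

\begin{Example}
Let $\Phi$ be an irreducible form of degree $e\ge2$ in $n+2$ variables, and $X=\{\Phi=0\}$. Then $\OO_X(e-1)$ is $0$-regular. By apolarity, $H^0(\OO_X(d))$ is dual to the space of forms $f$ of degree $d$ which satisfy $\Phi(\partial)f=0$. This space has dimension
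\[N=\binom{n+1+d}{n+1}-\binom{n+1+d-e}{n+1},\]
and the points of $X$ correspond to the solutions which are powers of linear forms.

Hence for $d\ge e+2$, a general solution is a sum of $\lceil N/(n+1)\rceil$ such powers, and of no fewer. For $d\ge e+3$, a general sum of $s<N/(n+1)$ such powers determines its summands. When $\Phi(\partial)$ is the Laplacian, the first statement is due to Canino and Flavi \cite{CF}, who also treat $d\le3$.
\end{Example}

\section{Questions}
We end with three problems which the method above does not settle.

1. Which of the bundles $F(2)$ are defective? The answer must include quadrics on $\PP^n$, cubics on $\PP^4$, quartics on $\PP^2,\PP^3,\PP^4$, and the first example of \S\ref{sec.ex}. Our argument breaks down because $H^0(F)$ need not be balanced.

2. Let $X$ be smooth and $A$ merely ample. Is $K_X+mA$ nondefective for all $m\ge n+6$? The example of quartics on $\PP^2$ shows that $n+5$ would not do.

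3. For points of multiplicity at most $\mu$, is there a number $c(\mu)$, independent of $X$ and of its dimension, such that general points have maximal rank for $F(c(\mu))$ whenever $F$ is $0$-regular? Theorems \ref{AH} and \ref{main} show that the least value of $c(2)$ is $5$.

\end{document}
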